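# Arbitrarily Many Mobility Edges in 1D Bichromatic Incommensurate Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuum Schrödinger operator with two incommensurate cosine potentials, the standard model of a bichromatic optical lattice. Numerical and experimental work on this model has found a single-particle mobility edge (SPME) with localized states below it and extended states above it. The associated intermediate phase closes as the primary lattice becomes deep. We prove that, for every irrational wavelength ratio, the number of SPMEs is unbounded as the two depths vary. When the primary depth $V_s$ is large and the secondary depth is a small multiple of $\sqrt{V_s}/\log V_s$, a cascade of order $\log V_s$ edges appears just below the top of the primary lattice. We find the leading coefficient of this count and the positions of the edges. Each band in the cascade has a localized center and two extended flanks, so half of the edges are inverted. The intermediate phase of these bands stays open as $V_s\to\infty$.

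## I. Background

In the Aubry-Andre (AA) model, all states localize at the same strength of the quasiperiodic potential [1,2]. Cold-atom experiments approximate this model by superposing two optical lattices. Li, Li, and Das Sarma [3], following work such as Ref. [4], showed numerically that the underlying continuum problem behaves differently. Its lowest band has an SPME, and hence an intermediate phase in which localized and extended states coexist. This phase was then observed [5], and the SPME of shallow lattices was mapped numerically [6]. The picture from these studies is a single threshold energy with localized states below it.

Rigorous results on the continuum problem are coarser. For Diophantine ratios, the bottom of the spectrum is localized when both lattices are strong [7], and the spectrum at high energies is absolutely continuous [8]. These theorems do not describe the transition in between.

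Two earlier results on multiple transitions are closest to ours. Fedotov and Klopp studied the adiabatic limit, in which the ratio of the wave numbers tends to zero [9]. Under conditions on tunneling actions, they found many alternations between singular and mostly absolutely continuous intervals [10]. That mechanism uses nonresonant intervals, which they note are absent for an even primary potential. Avila showed that suitably chosen perturbations of the critical AA chain alternate arbitrarily often between the two regimes [11]. Exact SPMEs are also known in special tight-binding models [12]. To our knowledge, no previous result gives multiple SPMEs for the two-cosine continuum potential at a prescribed ratio.

## II. Introduction

We show that the two-cosine potential has arbitrarily many SPMEs at every irrational ratio, the golden mean included.

The mechanism is a separation of energy scales. Near the top of the primary lattice, the transmission through one barrier varies on the scale $\sqrt{V_s}$. The bands are spaced by only about $\sqrt{V_s}/\log V_s$, because a classical particle lingers near the maximum. Many consecutive bands therefore have almost the same hopping amplitude. We show that each of them has an intermediate phase whose relative width does not shrink with $V_s$. Many bands are then in their intermediate phases at once.

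The proof combines three known tools: parabolic-cylinder matching, familiar from the periodic problem [13], Herman's complexification of the phase [14], and Avila's quantization theorem [11]. The new steps are the limiting transfer matrix of the quasiperiodic problem, its correction to the AA criterion, and the resulting count.

Section III defines the model and the number of SPMEs. Section IV states and proves the main result. Section V identifies the spectral types, and Section VI concludes. Three calculations are given in the appendices.

## III. The incommensurate lattice model

With the primary wave number and recoil energy set to one, the Hamiltonian of Ref. [3] is

$$
H_\phi=-\frac{d^2}{dx^2}+\frac{V_s}{2}\cos 2x+\frac{V_d}{2}\cos(2\alpha x+\phi). \tag{1}
$$

We fix an irrational $\alpha>0$. The spectrum $\Sigma$ does not depend on $\phi$. Let $T(E,\phi)$ be the transfer matrix across the cell $[-\pi/2,\pi/2]$. Moving to the next cell shifts $\phi$ by $\beta=2\pi\alpha$. The Lyapunov exponent at complex phase is

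$$
L(E,\varepsilon)=\lim_{n\to\infty}\frac1n\int_0^{2\pi}\log\big\|T(E,\phi+i\varepsilon+(n-1)\beta)\cdots T(E,\phi+i\varepsilon)\big\|\frac{d\phi}{2\pi}.
$$

We use two known facts for real $E$.

- The function $\varepsilon\mapsto L(E,\varepsilon)$ is nonnegative, even, convex, and piecewise linear with integer slopes [11].
- $E\notin\Sigma$ if and only if $T$ is uniformly hyperbolic [15]. This holds if and only if $L(E,0)>0$ and the slope at $\varepsilon=0$ vanishes [11].

We call $E\in\Sigma$ *localized* if $L(E,0)>0$, and *extended* if $L(E,\varepsilon)=0$ for all small $\varepsilon$. These are Avila's supercritical and subcritical regimes, and Section V justifies the names. The *number of SPMEs* in an interval is the largest $n$ for which the interval contains $n+1$ increasing energies of $\Sigma$ that are alternately localized and extended. As usual, an edge may fall in a gap.

**Lemma 1.** Let $E\in\Sigma$ and $h>0$.

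(a) If $L(E,h)<h$, then $E$ is extended.

(b) If $L(E,\varepsilon)=\varepsilon+\Lambda$ for $\varepsilon$ near $h$, then $L(E,0)=\max(0,\Lambda)$, and $E$ is extended exactly when $\Lambda<0$.

*Proof.* If the slope at $0^+$ vanishes, then $L(E,0)=0$ because $E\in\Sigma$, so $E$ is extended. In (a), convexity makes this slope less than 1, hence zero. In (b), every slope on $[0,h]$ is 0 or 1. If the initial slope is 1, then $L(E,0)=\Lambda\ge0$. If it is 0, then $\Lambda<L(E,0)=0$. ∎

**Lemma 2.** Let $M(\theta)\in SL(2,\mathbb C)$ be holomorphic and $2\pi$-periodic in a horizontal strip. Suppose that $|M_{11}|\ge5$ and that the other entries have modulus at most $3/2$. Then there is a unique holomorphic periodic $m$ with $|m|\le1$ and

$$
M(\theta)\binom{1}{m(\theta)}=r(\theta)\binom{1}{m(\theta+\beta)},\qquad r=M_{11}+M_{12}m .
$$

On each horizontal line, $M$ is uniformly hyperbolic with exponent $\langle\log|r|\rangle$, where $\langle\cdot\rangle$ is the mean over a period. The function $r$ is Lipschitz in $M$ and holomorphic in any parameter on which $M$ depends holomorphically.

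*Proof.* The map $m\mapsto(M_{21}+M_{22}m)/(M_{11}+M_{12}m)$ preserves the closed unit disk, and its derivative there has modulus at most $(2/7)^2$. The contraction principle gives $m$ and its dependence on $M$. The statement about the exponent follows from $|r|\ge7/2$ and $\det M=1$. ∎

## IV. A cascade of SPMEs below the top of the lattice

Put $\omega=\sqrt{V_s}$ and $\ell=\log\omega$. We measure energy from the top of the primary lattice by $E=V_s/2-2\omega y$, and we measure the secondary depth by

$$
B=\frac{V_d\log V_s}{8\sqrt{V_s}},\qquad A=B\,|\cos\pi\alpha| .
$$

The cosine is nonzero because $\alpha$ is irrational. Define

$$
\mu(y)=e^{\pi y}+\sqrt{1+e^{2\pi y}},\qquad S(y)=2\omega+\frac\pi2-y\log(8\omega)+\arg\Gamma(\tfrac12+iy),
$$

where the argument is continuous in $y$ and vanishes at $y=0$.

Fix $K>0$. On $[-2,K+1]$ we have $S'=-\ell+O_K(1)$. The solutions $y_j$ of $S(y_j)=j\pi$ in this interval are therefore spaced by $(\pi+o(1))/\ell$. Let $E_j$ be the corresponding energies, and let $\mu_j=\mu(y_j)$. Near $E_j$ we use the variables $s$ and $w$ defined by

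$$
E=E_j+\frac{2\omega}{\ell}s,\qquad w=\mu_js .
$$

*Band $j$* means the part of $\Sigma$ with $|s|\le2$. For large $V_s$ these sets cover all of the spectrum with $-1\le y\le K$. Finally, set

$$
\lambda_j=\frac{\mu_jA}{2},\qquad \tau_j=\frac{24}{A^2}\log\lambda_j+4\cos2\pi\alpha-2 . \tag{2}
$$

The number $\lambda_j$ is the effective AA coupling of band $j$, with critical value 1. Both $\lambda_j$ and $\tau_j$ decrease as $E_j$ increases.

Let $w_*$ be the top of the spectrum of the critical AA operator $\psi_{n+1}+\psi_{n-1}+2\cos(n\beta+\theta)\psi_n$. This spectrum is symmetric, and its density of states has second moment 4, so $2\le w_*\le4$. It contains 0, since the integrated density of states there is $1/2$, which is not a gap label.

**Theorem 1.** Let $\alpha>0$ be irrational and $0<\eta<1$. There is $A_0>0$ with the following property. Fix $0<A<A_0$ and $K\ge1+\pi^{-1}\log(1/A)$. Then for all sufficiently large $V_s$, locally uniformly in $A$:

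1. Band $j$ is entirely extended if $\tau_j\le-\eta$, and entirely localized if $\tau_j\ge w_*^2+\eta$.
2. If $\eta\le\tau_j\le w_*^2-\eta$, band $j$ has exactly two SPMEs. There are $w_j^-<0<w_j^+$ with $|(w_j^\pm)^2-\tau_j|\le\eta/4$ such that the band is localized on $(w_j^-,w_j^+)$ and extended outside $[w_j^-,w_j^+]$. All three pieces contain spectrum.
3. The spectrum with $E\ge V_s/2+2\sqrt{V_s}$ is entirely extended.
4. The number $N$ of SPMEs in $[V_s/2-2K\sqrt{V_s},\infty)$ satisfies

$$
1-\eta\;\le\;N\Big/\Big(\frac{w_*^2A^2}{24\pi^2}\log V_s\Big)\;\le\;1+\eta . \tag{3}
$$

In particular, for every irrational $\alpha$ and every $n$, there is an open set of depths $(V_s,V_d)$ for which Eq. (1) has at least $n$ SPMEs. The cascade lies near $E=V_s/2-(2/\pi)\sqrt{V_s}\log(1/A)$.

In the proof we first fix a large absolute constant $h$, then take $A$ small, and then take $V_s$ large. The symbol $o(1)$ refers to the last limit and is uniform in $j$ and locally uniform in $A$. Constants in $O(\cdot)$ in this section are independent of $A$, $K$ and $V_s$. Part 3 is proved in Appendix C.

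### A. The transfer matrix of one cell

**Proposition 1.** There is a change of basis that is holomorphic in $(s,\phi)$, periodic in $\phi$, and real for real arguments, and that conjugates the cocycle $(-1)^jT$ to

$$
M_j(s,\theta)=\begin{pmatrix}\mu_j\sin u&-\cos u\\ \cos u&\mu_j^{-1}\sin u\end{pmatrix}+o(1),\qquad u=s-A\cos\theta . \tag{4}
$$

Here $\theta$ is a real translate of $\phi$, and $\det M_j=1$. The error is uniform for complex $|s|\le2$ and $|\operatorname{Im}\theta|\le h+1$.

The proof is in Appendix A. The limit describes identical barriers separated by a quasiperiodically modulated phase $u$.

### B. Connection to the Aubry-Andre model

We drop the index $j$ and put $\delta=1/\mu=A/(2\lambda)$ and $g=w-2\lambda\cos\theta$. The matrix in Eq. (4) becomes

$$
M^0=\begin{pmatrix}\delta^{-1}\sin\delta g&-\cos\delta g\\ \cos\delta g&\delta\sin\delta g\end{pmatrix}. \tag{5}
$$

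At $\delta=0$ this is the AA transfer matrix. The SPMEs come from its first correction.

**Proposition 2.** Band $j$ is entirely extended if $\lambda\le1/2$ and entirely localized if $\lambda\ge2$. If $\lambda\ge1/2$, it lies in $|s|\le8A$. If $1/2\le\lambda\le2$, it lies in $|w|\le11$, and the conclusion of Lemma 1(b) holds with

$$
\Lambda(w)=\log\lambda+\frac{\delta^2}{6}\big(4\cos2\pi\alpha-2\lambda^2-w^2\big)+O(\delta^4)+o(1). \tag{6}
$$

The error bounds hold in $C^2[-12,12]$.

*Proof.* For real $s$ and $\theta$ we have $|M_{11}|\ge\mu|\sin s|-2\lambda-o(1)$, and the other entries have modulus at most $1+o(1)$. The cone argument of Lemma 2, applied on the real line, shows that energies in $\Sigma$ satisfy

$$
\mu|\sin s|\le2\lambda+6 . \tag{7}
$$

Suppose $\lambda\le1/2$. On $\operatorname{Im}\theta=h$ we have $|u-s|\le A\cosh h$. Equation (7) gives

$$
|M_{11}|\le(1+O(A))(7+\cosh h)+o(1),
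$$

and the other entries have modulus at most $3/2$. Thus $\|M\|\le0.6\,e^h$ for large $h$ and small $A$, and Lemma 1(a) applies.

Suppose $\lambda\ge1/2$. Equation (7) gives $|\sin s|\le7A$, so $|s|\le8A$. It also gives $|w|\le11$ if $\lambda\le2$.

Now allow complex $|s|\le20A$, take $|\operatorname{Im}\theta-h|<1$, and put $z=-\lambda e^{-i\theta}$. Then $\mu u=w+z+\lambda^2/z$ with $|w|\le40\lambda$. Hence $\mu u/z$ is as close to 1 as we wish when $h$ is large. Also $(\sin u)/u=1+O(A^2)$. Lemma 2 therefore applies, and $|r/z-1|<1/4$. By Cauchy's theorem,

$$
F=\log\lambda+\langle\log(r/z)\rangle
$$

does not depend on the horizontal line used for the mean. Since $|z|=\lambda e^{\operatorname{Im}\theta}$, for real $s$ and $\varepsilon$ near $h$ we get $L(E,\varepsilon)=\varepsilon+\Lambda$ with $\Lambda=\operatorname{Re}F$. If $\lambda\ge2$, then $\Lambda\ge\log(3/2)>0$.

For $1/2\le\lambda\le2$, define $F^0$ in the same way from Eq. (5). By Lemma 2, $F=F^0+o(1)$ uniformly on the complex disk $|w|\le20$. The function $F^0$ is holomorphic and bounded for $|w|\le20$ and for $\delta$ in a fixed disk about 0. It is even in $\delta$. Appendix B computes its first two Taylor coefficients, which gives Eq. (6). Cauchy's estimates in $w$ give the $C^2$ bound. ∎

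### C. Counting the edges

We now prove parts 1, 2 and 4 of Theorem 1. By Proposition 2, we only need to classify the bands with $1/2\le\lambda_j\le2$. For these, Eqs. (2) and (6) give

$$
\frac{6}{\delta^2}\Lambda(w)=\lambda_j^2\tau_j+4(1-\lambda_j^2)\cos2\pi\alpha-w^2+O(A^2)+o(1) \tag{8}
$$

in $C^2[-12,12]$. In particular, $\Lambda$ is strictly concave. If $|\tau_j|>200$, the right side has the sign of $\tau_j$ throughout $|w|\le11$, as part 1 requires. If $|\tau_j|\le200$, then $\lambda_j=1+O(A^2)$, and the right side is

$$
\tau_j-w^2+O(A^2)+o(1). \tag{9}
$$

It remains to locate the spectrum when $|\tau_j|\le200$. For real $\theta$ and $|w|\le12$, the matrix $M_j$ is then within $O(A^2)+o(1)$ of the critical AA transfer matrix. Fix a small $\eta'>0$, and take $A$ small and $V_s$ large.

Uniform hyperbolicity is an open condition, so band $j$ lies in $|w|\le w_*+\eta'$.

Next let $w_0\in\{0,\pm w_*\}$. The AA rotation number takes different values at $w_0-\eta'$ and $w_0+\eta'$, because $w_0$ is in the AA spectrum. The rotation number is continuous under uniform perturbations [14], so the same is true for $M_j$. It is also constant on any interval of uniform hyperbolicity [14,16]. Band $j$ therefore has a point within $\eta'$ of each of $0$, $w_*$ and $-w_*$.

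Choose $\eta'$ small compared with $\eta$, and make the error in Eq. (9) less than $\eta/4$. Parts 1 and 2 follow from Eq. (9) and strict concavity.

For part 4, let $n_1$ count the bands with $\eta\le\tau_j\le w_*^2-\eta$. Let $n_2$ count those with $-\eta<\tau_j<w_*^2+\eta$. These bands are disjoint and ordered like the $E_j$, since each lies in $|s|\le8A$. Part 2 gives $N\ge2n_1$.

By concavity, each of the $n_2$ bands contains at most one run of localized energies. The bands below them form a single localized run, and all higher energies are extended. Hence

$$
2n_1\le N\le2n_2+2 .
$$

Where $|\tau|\le200$, we have

$$
\frac{d\tau}{dy}=\frac{24}{A^2}\,\frac{\pi e^{\pi y}}{\sqrt{1+e^{2\pi y}}}=\frac{24\pi}{A^2}\big(1+O(A^2)\big).
$$

This range of $y$ lies inside $(-1,K)$ by the choice of $K$. The $y_j$ have density $(1+o(1))\ell/\pi$, so

$$
n_{1,2}=\frac{A^2\ell}{24\pi^2}\,(w_*^2\mp2\eta)\big(1+O(A^2)+o(1)\big).
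$$

Since $2\ell=\log V_s$ and $w_*^2\ge4$, Eq. (3) follows. ∎

### D. The intermediate phase for large $V_s$

The quantities $E_j$ and $\mu_j$ do not depend on $V_d$. We can therefore follow one band while $A$ increases from $1/\mu_j$ to $4/\mu_j$. By Theorem 1, the band passes from extended to localized, and it is mixed when $\tau_j$ lies between $0$ and $w_*^2$, up to errors $\eta$ at the ends. In this range $d\tau_j/d\log A=6\mu_j^2(1+O(\mu_j^{-2}))$.

The relative width in $V_d$ of the intermediate phase, the quantity called $\tilde W$ in Ref. [3], thus satisfies

$$
\frac{6\mu_j^2}{w_*^2}\,\tilde W\longrightarrow1 . \tag{10}
$$

The limit is taken first as $V_s\to\infty$ with $y_j\to y$, and then as $y\to\infty$. At any fixed large $y$, the width stays bounded away from zero however deep the lattice is. In the lowest band, by contrast, Ref. [3] finds that it decreases rapidly with depth.

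## V. Spectral signatures of the mobility edges

Theorem 1 needs no arithmetic condition on $\alpha$. The spectral types follow from it by known results, under the usual conditions.

**Theorem 2.** Fix $V_s$ and $V_d$.

(a) For every irrational $\alpha$ and almost every $\phi$, the spectral measures of $H_\phi$ are purely singular on the localized energies.

(b) For every Diophantine $\alpha$ and almost every $\phi$, they are purely absolutely continuous on the extended energies.

(c) For almost every $(\alpha,\phi)$, they are pure point on the localized energies, with exponentially decaying eigenfunctions.

*Proof.* Part (a) is the Ishii–Pastur theorem [17].

For (b), the almost reducibility theorem states that a subcritical cocycle can be conjugated arbitrarily close to a constant in a fixed strip [18]. Eliasson's theorem ([8], in the form of Theorem A.1 of Ref. [19]) then conjugates it to a constant, provided its rotation number $\rho$ is Diophantine with respect to $\alpha$. That constant is elliptic, so all solutions are bounded. By subordinacy theory, such energies carry no singular spectral weight [20].

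The number of states per cell is continuous in $E$ and equals $\pm2\rho$ modulo 1 [16]. The excluded values of $\rho$ have Lebesgue measure zero. The remaining extended energies therefore have zero density-of-states measure. This measure is the phase average of the local spectral measures, so those energies carry no weight for almost every $\phi$.

For (c) we use Theorem 1.1 of Ref. [21]. It concerns $-d^2/dt^2+V(t,\vartheta+\nu t)$ with $V$ analytic on the two-torus. If the Lyapunov exponent is positive on a compact energy interval for all $\nu$ in a Diophantine class, then Anderson localization holds on that interval for almost every $\vartheta$ and almost every $\nu$ in the class.

Suppose $L>0$ at $(\alpha_0,E_0)$ with $\alpha_0$ irrational. By continuity [22], $L>0$ for all nearby $E$ and nearby irrational $\alpha$. Choose integers $m,Q$ so that $(m/Q,(m+1)/Q)$ contains $\alpha_0$ and lies in this neighborhood. The substitution $x=\pi Qt$, $\alpha=(m+\nu)/Q$ puts Eq. (1) in the required form, with

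$$
V(t,\vartheta)=\tfrac12(\pi Q)^2\big[V_s\cos2\pi Qt+V_d\cos2\pi(mt+\vartheta)\big].
$$

The exponent is positive for every irrational $\nu\in(0,1)$. A countable union over such neighborhoods and over Diophantine classes proves (c). ∎

By Fubini's theorem and Theorem 1, for almost every $\alpha$ and every $n$ there is a set of depths of positive measure with the following property. For almost every $\phi$, the spectrum alternates at least $n$ times between Anderson-localized and purely absolutely continuous intervals.

## VI. Conclusion

We have proved three results for the two-cosine continuum potential at every irrational ratio.

1. The number of SPMEs is unbounded. Near and above the top of the primary lattice it grows like $\log V_s$, with the coefficient in Eq. (3).
2. The edges occur in pairs, at $w\approx\pm\sqrt{\tau_j}$ in each mixed band. The lower edge of each pair is inverted, with extended states below localized ones.
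3. The intermediate phase of these bands survives the deep-lattice limit, with the width in Eq. (10).

These results are asymptotic. The coefficient in Eq. (3) is small, so the cascade requires depths far beyond those of current experiments. We have not classified energies below $V_s/2-2K\sqrt{V_s}$, which include the lowest band. For the whole spectrum, Eq. (3) therefore gives a lower bound on the number of edges. We do not know whether the cascade persists at large $A$.

## Appendix A: The transfer matrix near the barrier top

We prove Proposition 1. The eigenvalue equation is

$$
\psi''+[p^2-2\omega Y(x)]\psi=0,\qquad p=\omega|\sin x|,\qquad Y(x)=y_j+\frac{B\cos(2\alpha x+\phi)-s}{\ell}.
$$

For $x\ne0$ we use the coordinates $(p^{1/2}\psi,\,p^{-1/2}\psi')$. Put

$$
R(\chi)=\begin{pmatrix}\cos\chi&\sin\chi\\-\sin\chi&\cos\chi\end{pmatrix},\qquad G=\begin{pmatrix}0&-\mu_j^{-1}\\ \mu_j&0\end{pmatrix}.
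$$

Fix a large $X$ and split the cell at $\pm x_0$, where $x_0=X/\sqrt{2\omega}$. Constants in this appendix may depend on $\alpha,h,K,B$, but not on $\omega$ or $X$.

**The barrier.** In the variable $\xi=\sqrt{2\omega}\,x$, the equation on $|\xi|\le X$ is

$$
\psi_{\xi\xi}+\big(\xi^2/4-y_j+o(1)\big)\psi=0 .
$$

Its transfer matrix differs by $o(1)$ from that of Weber's equation. The Weber solutions $W(y_j,\pm\xi)$ satisfy, as $\xi\to+\infty$ ([23], §12.14),

$$
W(y_j,\xi)=\sqrt{\frac{2}{\mu_j\xi}}\,\big[\cos\Theta+O(\xi^{-2})\big],\qquad W(y_j,-\xi)=\sqrt{\frac{2\mu_j}{\xi}}\,\big[\sin\Theta+O(\xi^{-2})\big],
$$

where

$$
\Theta(\xi)=\frac{\xi^2}{4}-y_j\log\xi+\frac\pi4+\frac12\arg\Gamma(\tfrac12+iy_j).
$$

These expansions can be differentiated and are uniform for bounded $y_j$. Write $\Theta=\Theta(X)$. Up to a common scalar and errors $O(X^{-2})$, the fundamental matrices at $X$ and $-X$ are, respectively,

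$$
R(\Theta)\begin{pmatrix}\mu_j^{-1/2}&0\\0&\mu_j^{1/2}\end{pmatrix},\qquad R(-\Theta)\begin{pmatrix}0&\mu_j^{-1/2}\\-\mu_j^{1/2}&0\end{pmatrix}.
$$

The transfer matrix across the barrier is thus $R(\Theta)GR(\Theta)+O(X^{-2})+o(1)$.

**The wells.** On $x_0\le|x|\le\pi/2$ put $P=p-Y/|\sin x|$. Then

$$
P/p=1+O(X^{-2}),\qquad P'/P=O(|x|^{-1}),\qquad P''/P=O(x^{-2}).
$$

The functions $P^{-1/2}\exp(\pm i\int P)$ solve exactly the equation with coefficient $P^2-P^{1/2}(P^{-1/2})''$. This coefficient differs from $p^2-2\omega Y$ by $O(x^{-2})$.

The imaginary part of $\int P$ is bounded, because $\operatorname{Im}Y=O(1/\ell)$ and $\int dx/|\sin x|=O(\ell)$. Variation of constants therefore gives an error of order

$$
\int_{x_0}^{\pi/2}\frac{dx}{x^2|P|}=O\Big(\frac1{\omega x_0^2}\Big)=O(X^{-2}).
$$

Also $P'/P^2=O(X^{-2})$. The transfer matrix on each side is thus $R(\int P)+O(X^{-2})$. Since $Y(x)-Y(0)=O(|x|/\ell)$, on either side we have

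$$
\int P\,dx=\omega\cos x_0-Y(0)\log\cot\frac{x_0}{2}+o(1)=\omega-\frac{X^2}{4}-\frac\ell2Y(0)-y_j\log\frac{\sqrt8}{X}+o(1).
$$

**Matching.** When we add $\Theta(X)$, the dependence on $X$ cancels. Using $S(y_j)=j\pi$, the sum is $\chi(\phi)+o(1)$, where

$$
\chi(\phi)=\tfrac12\,(j\pi+s-B\cos\phi).
$$

Letting first $\omega\to\infty$ and then $X\to\infty$ gives $T=R(\chi)GR(\chi)+o(1)$.

The matrix $C(\phi)=R(\chi(\phi-\beta))$ and its inverse are bounded, and

$$
C(\phi+\beta)^{-1}TC(\phi)=G\,R\big(\chi(\phi)+\chi(\phi-\beta)\big)+o(1).
$$

The angle equals $j\pi+s-B\cos(\pi\alpha)\cos(\phi-\pi\alpha)$. This is $j\pi+u$ if we take $\theta=\phi-\pi\alpha$, shifted by $\pi$ when $\cos\pi\alpha<0$. Conjugating by $\operatorname{diag}(\mu_j^{1/2},\mu_j^{-1/2})$ and then by $R(\pi/2)$ gives Eq. (4). ∎

## Appendix B: The correction to the Aubry-Andre criterion

We expand $F^0=\log\lambda+\langle\log(r/z)\rangle$ for the matrix (5). A subscript $-$ denotes evaluation at $\theta-\beta$. With $\zeta=e^{i\beta}$ we have $z_-=\zeta z$ and $g=z+w+\lambda^2/z$.

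Eliminating $m$ from Lemma 2, with the help of $\det M^0=1$, gives

$$
r=\frac{\sin\delta g}{\delta}+\frac{\cos\delta g}{\cos\delta g_-}\Big(\delta\sin\delta g_--\frac1{r_-}\Big).
$$

Write $r=r_0(1+\delta^2\sigma+O(\delta^4))$. At order zero, $r_0=g-1/r_{0,-}$. When $\delta=0$, Lemma 2 applies in the whole half-plane $\operatorname{Im}\theta>h-1$. Hence $r_0/z$ is holomorphic at $z=\infty$, with value 1, and $\langle\log(r_0/z)\rangle=0$.

At order $\delta^2$,

$$
\sigma=f+\frac{\sigma_-}{r_0r_{0,-}},\qquad f=-\frac{g^3}{6r_0}+\frac{g_-}{r_0}+\frac{g^2-g_-^2}{2r_0r_{0,-}} .
$$

Iterating this equation gives a series that converges in the half-plane. Since $f=-z^2/6+O(z)$ and $r_0r_{0,-}=\zeta z^2(1+O(1/z))$,

$$
\sigma=f+\frac{f_-}{r_0r_{0,-}}+O(z^{-2}).
$$

The mean $\langle\sigma\rangle$ is the constant term of the Laurent series at infinity. Using $g/r_0=1+1/(\zeta z^2)+O(z^{-3})$, the four contributions are as follows.

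| Term | Constant term |
|---|---|
| $-g^3/(6r_0)$ | $-(w^2+2\lambda^2+\zeta^{-1})/6$ |
| $g_-/r_0$ | $\zeta$ |
| $(g^2-g_-^2)/(2r_0r_{0,-})$ | $(\zeta^{-1}-\zeta)/2$ |
| $f_-/(r_0r_{0,-})$ | $-\zeta/6$ |

Their sum is $(\zeta+\zeta^{-1})/3-(w^2+2\lambda^2)/6$. Therefore

$$
F^0=\log\lambda+\frac{\delta^2}{6}\big(4\cos2\pi\alpha-2\lambda^2-w^2\big)+O(\delta^4).\qquad∎
$$

## Appendix C: Energies above the lattice

We prove part 3 of Theorem 1. For $y\le-1$ put $p=(\omega^2\sin^2x+2\omega|y|)^{1/2}$, which is positive and $\pi$-periodic. The substitution $v=p^{1/2}\psi$, $t=\int p\,dx$ gives $v_{tt}+(1+q)v=0$, where

$$
q\,dt=\Big[p^{-1/2}(p^{-1/2})''-\frac{2\omega B}{\ell p}\cos(2\alpha x+\phi)\Big]dx .
$$

The change of variables from $(\psi,\psi')$ to $(v,v_t)$ is periodic, so it preserves $L$. Across one cell, the norm of $(v,v_t)$ grows by a factor of at most $\exp\int|q|\,dt$.

On the cell, $|p'|\le\omega$, $|p''|\le2\omega^2/p$, and $p\ge c(\omega|x|+\sqrt\omega)$ for an absolute $c>0$. Hence

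$$
\int|p^{-1/2}(p^{-1/2})''|\,dx\le2\int\frac{\omega^2}{p^3}\,dx=O(1),\qquad\int\frac\omega p\,dx=O(\ell),
$$

uniformly in $y\le-1$. It follows that $L(E,h)\le C_1(1+Be^h)$ with an absolute constant $C_1$. Choose $h>2C_1$, and then choose $A_0$ so that $Be^h\le1$. Then $L(E,h)<h$, and Lemma 1(a) applies. ∎
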